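\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\title{Nonvanishing and Low-Lying Zeros of Automorphic $L$-Functions on $\Gamma_1(q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small \textsc{Abstract.} Fix $k\ge2$ and let $q$ be a large prime. We prove that a proportion at least $\frac35-o(1)$ of the newforms of weight $k$ on $\Gamma_1(q)$ have nonzero central $L$-value. The result is unconditional, and the forms are counted without weights. The best previous proportion was $\frac12$, for odd $k\ge5$. It follows that $J_1(q)$ has a quotient with finite Mordell--Weil group and dimension at least $(\frac35-o(1))\dim J_1(q)$. We also prove the Katz--Sarnak prediction for the one-level density of this family for Fourier support in $(-3,3)$. This too is unconditional; the best previous range was $(-\frac83,\frac83)$, under GRH.}

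\section{Introduction}

\subsection{Background}
Fix an integer $k\ge2$, and let $q$ be a large prime. Write $\mathcal X$ for the set of nonprincipal characters $\chi$ modulo $q$ with $\chi(-1)=(-1)^k$. For $\chi\in\mathcal X$, the normalized newforms of weight $k$, level $q$ and nebentypus $\chi$ form an orthogonal basis $\mathcal H_k(q,\chi)$ of $S_k(q,\chi)$. The family
\[
\F=\bigcup_{\chi\in\mathcal X}\mathcal H_k(q,\chi)
\]
has size $\asymp q^2$, and it contains all but $O(q)$ of the newforms of weight $k$ on $\Gamma_1(q)$. The \emph{harmonic average} of a function $X$ on $\F$ is
\[
\E[X]=\frac2{q-1}\sum_{f\in\F}\frac{\Gamma(k-1)}{(4\pi)^{k-1}\|f\|^2}X(f),\qquad
\|f\|^2=\iint_{\Gamma_0(q)\backslash\mathbb H}|f(z)|^2y^{k-2}\,dx\,dy .
\]
It satisfies $\E[1]=1+O(1/q)$. For an even Schwartz function $\phi$ with compactly supported Fourier transform, the \emph{one-level density} of $f$ is
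\[
D(f,\phi)=\sum_\rho\phi\Big(\frac{(\rho-\frac12)\log q}{2\pi i}\Big),
\]
with $\rho$ running through the nontrivial zeros of $L(s,f)$.

The family is expected to have unitary symmetry in the sense of Katz and Sarnak \cite{KS}. Thus $\E[D(f,\phi)]$ should tend to $\int\phi$ for every $\phi$, and $L(\frac12,f)$ should be nonzero for almost all $f$.

Iwaniec and Li \cite{IL} showed that averaging the Petersson formula over the nebentypus gives unusually strong orthogonality, and Chandee and Li \cite{CL} used this to evaluate a sixth moment. Djankovi\'c \cite{Dj} obtained the nonvanishing proportion $\frac13$. Zhou \cite{Zh} recently raised it to $\frac12$, with harmonic weights and for odd $k\ge5$, by using a mollifier of length $q^{1-\eps}$. Assuming the Generalized Riemann Hypothesis (GRH), Paul \cite{Pa} computed the one-level density for Fourier support in $(-\frac83,\frac83)$ and deduced the proportion $\frac58$. For comparison, the range found in \cite{ILS} for $\Gamma_0(q)$ under GRH is $(-2,2)$, and the unconditional range found in \cite{DPR} for Dirichlet characters of varying modulus is $(-2-\frac{50}{1093},2+\frac{50}{1093})$.

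\subsection{Statement of Results}
The main theorem says that a majority of the central values are nonzero.

\begin{theorem}[Nonvanishing]\label{thm:nv}
Fix $k\ge2$. As $q\to\infty$ through the primes,
\[
\#\{f\in\F:L(\tfrac12,f)\ne0\}\ge\Big(\frac35-o(1)\Big)\#\F .
\]
\end{theorem}

The proof occupies Section \ref{sec:moll}.

\begin{remark}
The same bound holds with harmonic weights; one takes $w=1$ in the proof.
\end{remark}

\begin{remark}
We do not lengthen Zhou's mollifier. We add a second piece that carries the root number, as Michel and VanderKam \cite{MV} did for Dirichlet $L$-functions, and we give the two pieces different lengths, as in \cite{KMN}. The difficulty is the mixed moment of the two pieces. We evaluate it for lengths up to $q^{1-\eps}$ and $q^{1/2-\eps}$.
\end{remark}

\begin{theorem}[One-Level Density]\label{thm:old}
Fix $k\ge2$ and an even Schwartz function $\phi$ with $\operatorname{supp}\widehat\phi\subset(-3,3)$. Then, unconditionally,
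\[
\E[D(f,\phi)]=\int_{-\infty}^\infty\phi(x)\,dx+O\Big(\frac1{\log q}\Big).
\]
\end{theorem}

The proof is in Section \ref{sec:old}. In Section \ref{sec:cor} we draw two consequences.

\begin{corollary}\label{cor:jac}
For prime $q\to\infty$, the Jacobian $J_1(q)$ has a quotient $A$ over $\mathbb Q$ such that $A(\mathbb Q)$ is finite and
\[
\dim A\ge\Big(\frac35-o(1)\Big)\dim J_1(q)=\Big(\frac1{40}-o(1)\Big)q^2 .
\]
\end{corollary}

\begin{corollary}\label{cor:grh}
If the Riemann Hypothesis holds for all $L(s,f)$ with $f\in\F$, then $\frac35$ may be replaced by $\frac23$ in Theorem \ref{thm:nv} and Corollary \ref{cor:jac}.
\end{corollary}

\begin{remark}
The conjectured proportion $1$, and the density conjecture for arbitrary support, remain open.
\end{remark}

\subsection{The Harmonic Weights}
From now on $\lambda(n)$ and $\chi$ denote the Hecke eigenvalues and the nebentypus of $f$, regarded as functions on $\F$. Following Kowalski and Michel \cite{KM}, we remove the harmonic weights by approximating $L(1,\operatorname{Ad}f)$. In our family an approximation of bounded length is enough. For $P\ge2$ put
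\begin{equation}\label{eq:w}
w=\prod_{p\le P}\sum_{0\le j\le j_0}\frac{\ov\chi(p^j)\lambda(p^{2j})}{p^j}=\sum_{r\mid R}\frac{\ov\chi(r)\lambda(r^2)}r,\qquad R=\prod_{p\le P}p^{j_0}.
\end{equation}
Each local factor is real. As $j_0\to\infty$ it tends, uniformly in $f$, to $(1+p^{-1})|1-z_p/p|^{-2}$, where $z_p$ is the ratio of the Satake parameters and $|z_p|=1$. We fix $j_0\ge P$, depending only on $P$, so large that $w>0$.

\begin{lemma}\label{lem:weight}
For any subsets $\mathcal G\subset\F$, one for each $q$,
\[
\limsup_{q\to\infty}\Big|\frac{\#\mathcal G}{\#\F}-\E[w\one_{\mathcal G}]\Big|\le P^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $A_f(s)=\sum_n\ov\chi(n)\lambda(n^2)n^{-s}$. Apart from the Euler factor at $q$, this is $L(s,\operatorname{Ad}f)/\zeta(2s)$. The Hecke relations give $\sum|\lambda(n)|^2n^{-s}=\zeta(s)A_f(s)$. By the Rankin--Selberg method, $\|f\|^2/A_f(1)$ therefore depends only on $k$ and $q$, and so
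\[
\#\mathcal G/\#\F=\E[A_f(1)\one_{\mathcal G}]\,/\,\E[A_f(1)].
\]
The adjoint $L$-function is entire \cite{GJ} and has conductor $q^2$. With $W_0$ as in Section \ref{sec:prelim}, a contour shift to $\Re s=\frac12+\eps$ and the convexity bound give
\[
A_f(1)=\sum_n\frac{\ov\chi(n)\lambda(n^2)}nW_0\Big(\frac n{q^{11/10}}\Big)+O(q^{-1/20+\eps}).
\]
Subtracting $w$ removes the terms with $n\mid R$, among them all $n\le P$. By \eqref{eq:point} below, the mean square of the remaining sum is at most $\sum_{n>P}n^{-2}+O(q^{-7/4+33/20+\eps})$. Hence $\E[|A_f(1)-w|]\le P^{-1/2}+o(1)$. The same formula gives $\E[w]=1+O(1/q)$. Since $P$ is arbitrary, $\E[A_f(1)]\to1$, and the lemma follows.
\end{proof}

\subsection{The Bilinear and Trilinear Bounds}
Summing over $\chi$ inside a twisted Kloosterman sum replaces the character by a congruence. The following two estimates exploit this congruence, and they are the main new ingredients. In both, $g$ is any unit modulo $q$, the coefficients satisfy $|a_m|,|b_n|\le1$, and the implied constants depend only on $k$ and $\eps$. Put
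\begin{equation}\label{eq:kappa}
\kappa(z)=\frac2{q-1}\sum_{\chi\in\mathcal X}\chi(z)=\one_{z\equiv1\,(q)}+(-1)^k\one_{z\equiv-1\,(q)}+O\Big(\frac1q\Big),\qquad\text{so that}\quad\sum_{z\bmod q}|\kappa(z)|\ll1.
\end{equation}

\begin{lemma}\label{lem:bi}
For $1\le M,N\le q^2$,
\[
\sum_{m\le M}\sum_{n\le N}\frac{a_mb_n}{\sqrt{mn}}\E[\chi(g)\lambda(m)\lambda(n)]
=\sum_{m\le\min(M,N)}\frac{a_mb_m\kappa(gm)}m+O\bigg(q^\eps\Big(\frac1q+\frac{M+N}{q^2}+\frac{MN}{q^3}\Big)^{1/2}\bigg).
\]
\end{lemma}

\begin{lemma}\label{lem:tri}
Let $\epsilon_f$ be the root number of $f$. For $1\le M,K\le q^2$, $1\le B<q$ and real $t$,
\[
\sum_{\substack{m\le M\\q\nmid m}}\sum_{\ell\le B}\sum_{j\le K}\frac{a_mb_\ell j^{it}}{\sqrt{m\ell j}}\E[\epsilon_f\chi(g\ell)\lambda(m)\ov\lambda(\ell j)]
\ll q^\eps(1+|t|)\bigg(\frac{MK}{q^2}+\frac{BK}q+\frac{\sqrt{MBK}}{q^{3/2}}+\frac{MB^2K}{q^3}\bigg)^{1/2}.
\]
\end{lemma}

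Both proofs are given in Section \ref{sec:bounds} and use only Section \ref{sec:prelim}.

\section{Preliminaries and Notation}\label{sec:prelim}

\begin{itemize}
\item We write $e(x)=e^{2\pi ix}$, and $\|\xi\|$ is the distance from a real number $\xi$ to $\mathbb Z$. The Mellin transform of $W$ is $\widetilde W$. The divisor function is $\tau(n)$ and the Gauss sum is $\tau(\chi)$. A star restricts a sum to reduced residues. Rational numbers prime to $q$ are identified with their classes modulo $q$. The small constant $\eps>0$ may change from line to line. Outside Lemmas \ref{lem:bi} and \ref{lem:tri}, implied constants may depend on all fixed data, including $P$.

\item We have $|\lambda(n)|\le\tau(n)$ by Deligne's theorem, $|\lambda(q)|=1$, and $\lambda(m)=\chi(m)\ov\lambda(m)$ for $q\nmid m$. The \textbf{Hecke relations} are
\begin{equation}\label{eq:hecke}
\lambda(m)\lambda(n)=\sum_{d\mid(m,n)}\chi(d)\lambda\Big(\frac{mn}{d^2}\Big),\qquad
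\lambda(mn)=\sum_{d\mid(m,n)}\mu(d)\chi(d)\lambda\Big(\frac md\Big)\lambda\Big(\frac nd\Big).
\end{equation}

\item Let $Q=\sqrt q/2\pi$. The entire function $\Lambda(s,f)=Q^s\Gamma(s+\frac{k-1}2)L(s,f)$ satisfies the \textbf{functional equation} \cite[Chapter 14]{IK}
\begin{equation}\label{eq:root}
\Lambda(s,f)=\epsilon_f\Lambda(1-s,\ov f),\qquad\epsilon_f=i^{-k}\tau(\chi)\ov\lambda(q)q^{-1/2}.
\end{equation}
For $W\in C_c^\infty(0,\infty)$ and $N\ge1$, it follows that
\begin{equation}\label{eq:dual}
\sum_n\frac{\lambda(n)}{\sqrt n}W\Big(\frac nN\Big)=\frac{\epsilon_f}{2\pi}\int_{\mathbb R}\widetilde W(-it)\frac{\Gamma(\frac k2+it)}{\Gamma(\frac k2-it)}\Big(\frac{Q^2}N\Big)^{it}\sum_{j\le q^{1+\eps}/N}\frac{\ov\lambda(j)}{j^{1/2+it}}\,dt+O(q^{-100}).
\end{equation}
To see this, apply Mellin inversion and \eqref{eq:root}, and move the contour far to the right in the omitted terms. In particular, the sum is negligible for $N>q^{1+\eps}$.

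\item Fix a smooth $W_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put
\[
L=L(\tfrac12,f),\qquad L_{\le N}=\sum_n\frac{\lambda(n)}{\sqrt n}W_0\Big(\frac nN\Big),\qquad L_N=L_{\le N}-L_{\le N/2}.
\]
The same contour shift gives $L=L_{\le N}+O(q^{-100})$ for $N\ge q^{1+\eps}$.

\item We separate variables in \textbf{Bessel functions} as follows. Let $W\in C_c^\infty(0,\infty)$ and $z>0$, and let $\Phi$ be the Mellin transform of $W(x)J_{k-1}(zx)$. Then
\begin{equation}\label{eq:bessel}
\int_{\mathbb R}|\Phi(it)|\Big(1+\frac{|t|}{1+z}\Big)dt\ll\min(1,z),
\end{equation}
uniformly for $W$ with fixed support and bounded derivatives. Indeed, on the support of $W$ we have $(x\frac d{dx})^jJ_{k-1}(zx)\ll\min(z,z^{-1/2})(1+z)^j$. Plancherel's theorem gives $\int|\Phi(it)|^2(1+\frac{|t|}{1+z})^4dt\ll\min(z^2,z^{-1})$, and Cauchy--Schwarz gives \eqref{eq:bessel}.

\item For any $\chi$ with $\chi(-1)=(-1)^k$, the \textbf{Petersson formula} \cite[Proposition 14.5]{IK} reads
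\begin{equation}\label{eq:pet}
\sum_f\ov{\rho_f}(m)\rho_f(n)=\one_{m=n}+2\pi i^{-k}\sum_{q\mid r}\frac1rJ_{k-1}\Big(\frac{4\pi\sqrt{mn}}r\Big)\sumstar_{d\bmod r}\chi(d)e\Big(\frac{md+n\ov d}r\Big).
\end{equation}
Here $f$ runs over an orthogonal basis of $S_k(q,\chi)$, and $\rho_f(n)$ is its $n$th Fourier coefficient multiplied by $\Gamma(k-1)^{1/2}(4\pi n)^{(1-k)/2}\|f\|^{-1}$. To obtain $\E[\chi(g)\ov\lambda(m)\lambda(n)]$, one multiplies $\one_{m=n}$ by $\kappa(g)$ and replaces $\chi(d)$ by $\kappa(gd)$.

\item Restrict the sum over $d$ in \eqref{eq:pet} to one class modulo $q$. Detecting the class with additive characters, we see from \textbf{Weil's bound} that the restricted sum is at most $\tau(r)(n,r)^{1/2}r^{1/2}$ in absolute value. Hence the moduli $r>q^{200}$ contribute $O(mnq^{-98})$. This is negligible in every application, and \emph{we always discard these moduli}.

If $r=cq$ with $q\nmid c$, the restricted sum has the absolute value of the Kloosterman sum $S(m\ov q,n\ov q;c)$, which is at most $\tau(c)(n,c)^{1/2}c^{1/2}$. Using these two bounds, \eqref{eq:kappa} and $J_{k-1}(x)\ll x^{3/4}$, we get
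\begin{equation}\label{eq:point}
\E[\chi(g)\ov\lambda(m)\lambda(n)]=\one_{m=n}\kappa(g)+O\big(q^{-7/4+\eps}(mn)^{3/8}\big)\qquad(m,n\le q^4,\ q\nmid n).
\end{equation}

\item For each $\chi$, including the principal character, and $N\le q^4$, we have the standard \textbf{spectral large sieve}
\begin{equation}\label{eq:ls}
\sum_f\Big|\sum_{n\le N}a_n\rho_f(n)\Big|^2\ll q^\eps\Big(1+\frac Nq\Big)\sum_{n\le N}|a_n|^2 .
\end{equation}
This follows from \eqref{eq:pet} and \eqref{eq:bessel}, because the sum over $d$, as a matrix in $m,n\le N$, has norm at most $r+N$.

\item The \textbf{classical large sieve} \cite[Chapter 7]{IK} states that, for $C\ge1$,
\begin{equation}\label{eq:als}
\sum_{c\le C}\ \sumstar_{x\bmod c}\Big|\sum_{0\le v\le U}a_ve\Big(\frac{vx}c\Big)\Big|^2\ll(C^2+U)\sum_v|a_v|^2.
\end{equation}
For $U\ge1$ and arbitrary real points $\xi_i$ we also have
\begin{equation}\label{eq:spacing}
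\sum_{0\le v\le U}\Big|\sum_ic_ie(v\xi_i)\Big|^2\ll U\sum_{\substack{i,i'\\\|\xi_i-\xi_{i'}\|\le1/U}}|c_i|^2 .
\end{equation}
For this, insert a majorant of $\one_{[0,1]}(v/U)$ with Fourier support in $[-1,1]$, apply Poisson summation, and use $2|c_ic_{i'}|\le|c_i|^2+|c_{i'}|^2$.

\item We keep track of main terms with a \textbf{compact group}. Let $S$ be a finite set of primes. For $(t_p)\in U(2)^S$, put $\chi(p)=\det t_p$ and $\lambda(p^j)=\operatorname{tr}\operatorname{Sym}^jt_p$, and extend multiplicatively. The functions $\chi(g)\lambda(n)$, with $g\in\mathbb Q_{>0}$ and $n\in\mathbb N$ composed of primes in $S$, are the irreducible characters. They obey \eqref{eq:hecke}, and the Haar mean $\langle\cdot\rangle$ satisfies
\begin{equation}\label{eq:haar}
\langle\chi(g)\ov\lambda(m)\lambda(n)\rangle=\one_{m=n}\one_{g=1},\qquad\langle\chi(g)\lambda(m)\lambda(n)\rangle=\one_{m=n}\one_{gm=1}.
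\end{equation}
Let $\mathcal A$ be the span of these characters for $S=\{p\le P\}$. Through the Satake parameters, its elements are also functions on $\F$. It contains $w$, with $\langle w\rangle=1$, and it contains
\[
\Pi=\prod_{p\le P}\Big(1-\frac{\lambda(p)}{\sqrt p}+\frac{\chi(p)}p\Big),\qquad\text{for which}\qquad\Pi^{-1}=\sum_{p\mid n\Rightarrow p\le P}\frac{\lambda(n)}{\sqrt n}.
\]
Finally, put $\varrho_P=\prod_{p\le P}(1-p^{-1})$ and $\sigma_P=\prod_{p>P}(1-p^{-2})$.
\end{itemize}

\section{The Mollified Moments}\label{sec:moll}

\subsection{The Mollifier}
Fix $0<\theta<1$ and put $y=q^\theta$. Let $\mathcal D$ be the set of squarefree $d\le y$ with no prime factor $p\le P$. Then
\[
G=\sum_{d\in\mathcal D}\frac1d=\varrho_P\sigma_P\log y+O(1).
\]
As in Selberg's sieve, define
\[
\xi_d=\frac{\mu(d)\one_{\mathcal D}(d)}G,\qquad x_n=\sum_{a\ge1}\frac{\mu(a)\xi_{na}}a,\qquad\M_\theta=\sum_n\frac{x_n\lambda(n)}{\sqrt n},\qquad X_\theta=L\,\Pi\,\M_\theta .
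\]
The coefficients $x_n$ are supported on $\mathcal D$, with $x_1=1$ and $|x_n|\le1$. Theorem \ref{thm:nv} rests on two lemmas, in which $P$ is fixed and $q\to\infty$.

\begin{lemma}\label{lem:mixed}
We have $\E[wX_\theta]\to1$ for $0<\theta<1$. Moreover, $\E[wX_{\theta_1}X_{\theta_2}]\to1$ for $0<\theta_1<1$ and $0<\theta_2<\frac12$.
\end{lemma}

\begin{lemma}\label{lem:square}
We have $\E[w|X_\theta|^2]\to\sigma_P^{-1}(1+\theta^{-1})$ for $0<\theta<1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:nv}]
Put $X=\theta_1X_{\theta_1}+\theta_2\ov{X_{\theta_2}}$ and $\Theta=\theta_1+\theta_2$. By the lemmas, $\E[wX]\to\Theta$ and
\[
\E[w|X|^2]\to\sigma_P^{-1}(\theta_1^2+\theta_2^2+\Theta)+2\theta_1\theta_2\le\sigma_P^{-1}(\Theta^2+\Theta).
\]
Since $w>0$, and $X=0$ whenever $L=0$, Cauchy--Schwarz gives
\[
\liminf_{q\to\infty}\E[w\one_{L\ne0}]\ge\sigma_P\frac\Theta{1+\Theta}.
\]
Let $\Theta\to\frac32$. By Lemma \ref{lem:weight}, the unweighted proportion has lower limit at least $\frac35\sigma_P-P^{-1/2}$. Now let $P\to\infty$.
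\end{proof}

\subsection{Proof of Lemma \ref{lem:mixed}}
By a \emph{polynomial of length $N$} we mean a sum $\sum_{n\le N}c_n\lambda(n)n^{-1/2}$ with $c_n\ll1$ independent of $f$. Let $F\in\mathcal A$ be fixed, and let $A$ be a product of at most two polynomials whose lengths multiply to $M$. By \eqref{eq:hecke}, $FA$ is a sum of $O(1)$ expressions
\begin{equation}\label{eq:expand}
\sum_{d\ll M}\frac{\chi(gd)}d\sum_{m\ll M}\frac{a_{d,m}\lambda(m)}{\sqrt m},\qquad a_{d,m}\ll q^\eps,
\end{equation}
where $g$ lies in a finite set of positive rationals depending on $F$.

Let $A'$ be another such product, of total length $M'$, and expand it in the same way with variables $d',m'$. Suppose that $M,M'\ll q^{2-\eta}$ and $MM'\ll q^{3-\eta}$ for a fixed $\eta>0$. We claim that
\begin{equation}\label{eq:model}
\E[FAA']=\langle FAA'\rangle+o(1).
\end{equation}
Apply Lemma \ref{lem:bi} for each $d,d'$. The error terms save a power of $q$. The main terms have weight $\kappa(gn)/n$, where $n=dd'm$. If $gn\equiv\pm1\pmod q$ and $gn\ne1$, then $n\gg q$. So by \eqref{eq:kappa} the terms with $gn\ne1$ contribute $O(q^{-1+\eps})$. By \eqref{eq:haar}, the terms with $gn=1$ sum to $\kappa(1)\langle FAA'\rangle$. This proves \eqref{eq:model}.

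Translation by the center of $U(2)^S$ shows that $\langle F\lambda(n_1)\cdots\lambda(n_i)\rangle=0$ unless $n_1\cdots n_i$ lies in a finite set, depending on $F$, of integers composed of primes $p\le P$. In such a mean only the term $x_1=1$ of a mollifier survives. Hence, for large $N$,
\begin{equation}\label{eq:means}
\langle w\Pi L_{\le N}\M_\theta\rangle=\langle w\Pi^2L_{\le N}^2\M_{\theta_1}\M_{\theta_2}\rangle=\langle w\rangle=1 .
\end{equation}
Taking $A=\M_\theta$ and $A'=L_{\le q^{1+\eps}}$ in \eqref{eq:model} proves the first assertion.

For the second, let $N_0=q^{3/4}$, and let $N$ run through $2N_0,4N_0,\dots$ until it first exceeds $q^{1+\eps}$. Then
\[
L^2=L_{\le N_0}^2+\sum_NL_NL'_N+O(q^{-90}),\qquad L'_N=L_{\le N}+L_{\le N/2}.
\]
Since $\frac32+\theta_1+\theta_2<3$, we may apply \eqref{eq:model} with $A=L_{\le N_0}\M_{\theta_1}$ and $A'=L_{\le N_0}\M_{\theta_2}$. By \eqref{eq:means}, the term $L_{\le N_0}^2$ contributes $1+o(1)$. It remains to save a power of $q$ in
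\begin{equation}\label{eq:piece}
\E[w\Pi^2L_NL'_N\M_{\theta_1}\M_{\theta_2}].
\end{equation}

The terms of $L'_N$ with $q\mid n$ sum to $O(q^{-1/2+\eps})$ for each $f$. Also $\M_{\theta_2}\ll q^{1/4}$, and $\E[|L_N\M_{\theta_1}|]\ll q^\eps$ by \eqref{eq:ls}. We may therefore delete these terms at a cost of $O(q^{-1/4+\eps})$. After this, $w\Pi^2L'_N\M_{\theta_1}$ has an expansion \eqref{eq:expand} with $q\nmid m$ and $M\asymp Nq^{\theta_1}$.

Apply \eqref{eq:dual} to $L_N$. The dual sum has length $K=q^{1+\eps}/N\le q^{1/4+\eps}$, and we may assume $K\ge1$. Multiplying it by $\M_{\theta_2}$ and using \eqref{eq:hecke} gives
\[
\M_{\theta_2}\sum_{j\le K}\frac{\ov\lambda(j)}{j^{1/2+it}}=\sum_{d\le K}\frac1{d^{1+it}}\sum_{\ell\le q^{\theta_2}/d}\ \sum_{j\le K/d}\frac{x_{d\ell}\,j^{-it}}{\sqrt{\ell j}}\chi(\ell)\ov\lambda(\ell j).
\]
Lemma \ref{lem:tri} now applies with $MK\ll q^{1+\theta_1+\eps}$ and $B\le q^{\theta_2}$. The factor $1+|t|$ is absorbed by the decay of $\widetilde W$. Thus \eqref{eq:piece} is
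\[
\ll q^{-1/4+\eps}+q^\eps\big(q^{\theta_1-1}+q^{\theta_2-3/4}+q^{(\theta_1+\theta_2-2)/2}+q^{\theta_1+2\theta_2-2}\big)^{1/2}.
\]
All four exponents in the bracket are negative. \qed

\subsection{Proof of Lemma \ref{lem:square}}
We need a twisted second moment. For odd $k\ge5$, the mollified mean square was evaluated up to length $q^{1-\eps}$ by Zhou \cite{Zh}. The version below, proved differently in Section \ref{sec:twist}, allows every $k\ge2$ and the weight $w$.

\begin{lemma}\label{lem:twist}
Fix $F\in\mathcal A$ and $\theta<1$. There is a constant $c_F$ such that, for all positive integers $a,b\le q^\theta$ with no prime factor $p\le P$,
\[
\E[F\,\ov\chi(b)\lambda(ab)|L|^2]=\frac1{\sqrt{ab}}\Big(\varrho_P\langle F|\Pi|^{-2}\rangle\log\frac q{ab}+c_F+O\big((a+b)q^{-1+\eps}\big)\Big).
\]
\end{lemma}

By \eqref{eq:hecke},
\[
|\M_\theta|^2=\sum_{d,a,b}\frac{x_{da}x_{db}}{d\sqrt{ab}}\ov\chi(b)\lambda(ab).
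\]
Apply Lemma \ref{lem:twist} with $F=w|\Pi|^2$. The errors total $O(q^{\theta-1+\eps})$. M\"obius inversion and Mertens' estimate give
\[
\sum_a\frac{x_{da}}a=\xi_d,\qquad\sum_a\frac{x_{da}\log a}a=\sum_n\frac{\Lambda(n)\xi_{dn}}n=-\xi_d\Big(\log\frac yd+O(\log\log q)\Big).
\]
Therefore, by partial summation,
\[
\E[w|X_\theta|^2]=\frac{\varrho_P}{G^2}\sum_{d\in\mathcal D}\frac1d\Big(\log q+2\log\frac yd+O(\log\log q)\Big)+o(1)=\frac{\varrho_P(\log q+\log y)}G+o(1).
\]
This tends to $\sigma_P^{-1}(1+\theta^{-1})$. \qed

\subsection{Proof of Lemma \ref{lem:twist}}\label{sec:twist}
By linearity we may take $F=\chi(g)\lambda(\nu)$. Put $\alpha=ag\nu$, $\beta=b/g$ and $\ell=\alpha\beta=ab\nu$. Let $\delta=1$ if $\alpha$ and $\beta$ are both integers, and $\delta=0$ otherwise. Then $\delta=1$ exactly when $1/g$ is an integer dividing $\nu$. From \eqref{eq:hecke} and \eqref{eq:haar} we get $\varrho_P\langle F|\Pi|^{-2}\rangle=\delta\nu^{-1/2}$. So it suffices to prove
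\begin{equation}\label{eq:goal}
\E[\ov\chi(\beta)\lambda(\ell)|L|^2]=\frac\delta{\sqrt\ell}\Big(\log\frac q\ell+c_k\Big)+O\Big(\frac{\alpha+\beta}{\sqrt\ell}q^{-1+\eps}\Big)
\end{equation}
with $c_k$ depending only on $k$. We shall twice use the following fact:
\begin{equation}\label{eq:rigid}
\text{if $v>0$, $v\mid\ell$ and $v\equiv\pm\beta\pmod q$, then the sign is $+$ and $v=\beta$.}
\end{equation}
To prove it, let $n_0\ll1$ be a common denominator of $\alpha$ and $\beta$, and write $v=v_1v_2$ with $v_1\mid n_0\alpha$ and $v_2\mid n_0\beta$. Then $n_0v_1\equiv\pm n_0\beta/v_2\pmod q$. Both $n_0v_1$ and $n_0\beta/v_2$ are positive integers of size $O(q^\theta)$, so the sign is $+$ and they are equal.

\subsubsection*{The diagonal}
Put
\[
\gamma(u)=e^{u^2}\frac{\Gamma(\frac k2+u)^2}{\Gamma(\frac k2)^2},\qquad V(x)=\frac1{2\pi i}\int_{(2/3)}\gamma(u)x^{-u}\frac{du}u .
\]
The functional equation gives $|L|^2=2\sum_{m,n}\lambda(m)\ov\lambda(n)(mn)^{-1/2}V(mn/Q^2)$. By \eqref{eq:hecke}, the left side of \eqref{eq:goal} equals
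\begin{equation}\label{eq:open}
2\sum_{v\ell'=\ell}\sum_{m,n}\frac{V(vmn/Q^2)}{\sqrt{vmn}}\E[\chi(v/\beta)\ov\lambda(n)\lambda(\ell'm)].
\end{equation}
If $k$ is even, we add to this average the Petersson sum \eqref{eq:pet} of the principal character. In a basis of eigenforms for the Hecke operators prime to $q$, the added term is
\[
\frac4{q-1}\sum_f\lambda_f(\ell)\sum_{m,n}\frac{\rho_f(m)\ov{\rho_f}(n)}{\sqrt{mn}}V\Big(\frac{mn}{Q^2}\Big).
\]
Truncate at $m,n\le q^{1+\eps}$, separate the variables on the line $\Re u=\eps$, and use \eqref{eq:ls}. The added term is then $O(q^{-1+\eps})$, which is acceptable. So we may apply the Petersson formula to \eqref{eq:open} with $\kappa(z)$ replaced by $\one_{z\equiv1}+(-1)^k\one_{z\equiv-1}$. By \eqref{eq:rigid}, the diagonal $n=\ell'm$ contributes
\begin{equation}\label{eq:diag}
\frac{2\delta}{\sqrt\ell}\cdot\frac1{2\pi i}\int_{(2/3)}\gamma(u)\zeta(1+2u)\Big(\frac{Q^2}\ell\Big)^u\frac{du}u .
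\end{equation}

\subsubsection*{The non-diagonal terms}
These are indexed by triples $(v,r,d)$ with $v\ell'=\ell$, $q\mid r$, $r\le q^{200}$, and $d$ a unit modulo $r$ with $vd\equiv\beta\pmod q$. Let $h_1,h_2\in(-r/2,r/2]$ be the residues of $\ell'\ov d$ and $d$ modulo $r$. They are nonzero, and
\[
h_1\equiv\alpha\pmod q,\qquad vh_2\equiv\beta\pmod q,\qquad h_1h_2\equiv\ell'\pmod r.
\]
Put
\[
\Omega(x)=\frac1{\sqrt x}V\Big(\frac{vx}{Q^2}\Big)J_{k-1}\Big(\frac{4\pi\sqrt{\ell'x}}r\Big),\qquad Z(\xi,s)=\sum_{n\ge1}\frac{e(n\xi)}{n^s}.
\]
The function $\widetilde\Omega$ is holomorphic for $\Re s>0$ and decays rapidly on vertical lines. For $\xi\notin\mathbb Z$, the function $Z(\xi,s)$ is entire, with polynomial growth in vertical strips. So the triple contributes
\begin{equation}\label{eq:triple}
\frac{4\pi i^{-k}}{r\sqrt v}\sum_\pm\frac{(\pm1)^k}{2\pi i}\int_{(\eps)}\widetilde\Omega(s)Z\Big(\pm\frac{h_1}r,s\Big)Z\Big(\pm\frac{h_2}r,s\Big)ds .
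\end{equation}

Split $\Omega$ into smooth dyadic pieces $x\asymp x_0$, and apply \eqref{eq:bessel} to each in the variable $\sqrt{x/x_0}$. Since $(1+z)\min(1,z)\ll z$, we get
\begin{equation}\label{eq:omega}
\int_{\mathbb R}|\widetilde\Omega(\eps+it)|(1+|t|)\,dt\ll\sum_{x_0\in2^{\mathbb Z}}x_0^{\eps-1/2}\frac{\sqrt{\ell'x_0}}r\Big(1+\frac{x_0}q\Big)^{-1}\ll\frac{q^\eps\sqrt{\ell'}}r .
\end{equation}
For $0<\xi<1$, Hurwitz's formula states that
\[
Z(\xi,s)=\Gamma(1-s)(2\pi)^{s-1}\big(e^{\pi i(1-s)/2}\zeta(1-s,\xi)+e^{-\pi i(1-s)/2}\zeta(1-s,1-\xi)\big).
\]
For $s=\eps+it$ and $\frac12\le x\le\frac32$ we have $\zeta(1-s,x)\ll(1+|t|)^\eps$. Hence, for $0<|\xi|\le\frac12$,
\begin{equation}\label{eq:Z}
Z(\xi,s)=\Gamma(1-s)(2\pi|\xi|)^{s-1}e^{\pi i\operatorname{sgn}(\xi)(1-s)/2}+O\big((1+|t|)^{1/2}\big)\ll\frac{(1+|t|)^{1/2}}{|\xi|}.
\end{equation}

Consider first the triples with $h_1h_2\ne\ell'$. By \eqref{eq:omega} and \eqref{eq:Z}, each contributes $O(q^\eps\sqrt\ell/|h_1\cdot vh_2|)$. The pair $(h_1,vh_2)$ differs from $(\alpha,\beta)$. It determines the triple up to $O(q^\eps)$ choices, because $v\mid\ell$ and $r\mid h_1h_2-\ell'$. An integer congruent to $\alpha$ modulo $q$ either equals $\alpha$ or has absolute value $\gg q$, and likewise for $\beta$. So these triples contribute
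\[
\ll q^\eps\sqrt\ell\Big(\frac1{\alpha q}+\frac1{\beta q}+\frac1{q^2}\Big)\ll\frac{\alpha+\beta}{\sqrt\ell}q^{-1+\eps}.
\]

\subsubsection*{The second main term}
Now let $h_1h_2=\ell'$. By \eqref{eq:rigid} applied to $v|h_2|$, we have $vh_2=\beta$ and $h_1=\alpha$. This forces $\delta=1$, which we now assume. These triples are given by $v\mid\beta$, $r=cq$ with $(c,\beta/v)=1$, and $d=\beta/v$.

Replace each $Z$ in \eqref{eq:triple} by its leading term from \eqref{eq:Z}. By \eqref{eq:omega} this costs $O(q^\eps r^{-1}\sqrt\ell(\alpha^{-1}+\beta^{-1}))$, which is acceptable after summing over $v$ and $r$. Rescaling the variable in $\widetilde\Omega$ by $4\pi^2\ell'/r^2$, we find that \eqref{eq:triple} becomes $2\ell^{-1/2}\Psi((vc)^2q/\ell)$, where
\[
\Psi(Y)=\frac1{2\pi i}\int_{(\eps)}2\cos\big(\pi(1-s-\tfrac k2)\big)\Gamma(1-s)^2\int_0^\infty x^{s-3/2}V(Yx)J_{k-1}(2\sqrt x)\,dx\,ds .
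\]
Move the contour to $\Re s=\frac34$, put $z=1-s$, and insert the definition of $V$. We use
\[
\int_0^\infty x^{\omega-1}J_{k-1}(2\sqrt x)\,dx=\frac{\Gamma(\frac{k-1}2+\omega)}{\Gamma(\frac{k+1}2-\omega)},
\]
which converges absolutely at $\Re\omega=-\frac5{12}$. This gives
\[
\Psi(Y)=\frac1{2\pi i}\int_{(2/3)}\gamma(u)I(u)Y^{-u}\frac{du}u,\qquad
I(u)=\frac1{2\pi i}\int_{(1/4)}\frac{\Gamma(\frac k2-u-z)}{\Gamma(\frac k2+u+z)}\Gamma(z)^2\,2\cos\big(\pi(z-\tfrac k2)\big)\,dz .
\]
The double integral converges absolutely by Stirling's formula. By the reflection formula, the integrand of $I(u)$ is $O_u(|z|^{-7/3})$ in $\Re z\ge\frac14$, away from its poles $z=\frac k2-u+n$ with $n\ge0$. Closing the contour to the right and using Gauss's evaluation of ${}_2F_1$ at $1$, we obtain
\[
I(u)=2\cos(\pi u)\sum_{n\ge0}\frac{\Gamma(\frac k2-u+n)^2}{n!\,\Gamma(k+n)}=2\cos(\pi u)\Gamma(2u)\frac{\Gamma(\frac k2-u)^2}{\Gamma(\frac k2+u)^2}.
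\]

Since $\Psi(Y)\ll Y^{-2/3}$, the condition $r\le q^{200}$ may be dropped. Then $n=vc$ runs exactly once through the positive integers, with $v=(n,\beta)$. We have $2\cos(\pi u)\Gamma(2u)\zeta(2u)=(2\pi)^{2u}\zeta(1-2u)$, so
\begin{align*}
\sum_{n\ge1}\Psi\Big(\frac{n^2q}\ell\Big)&=\frac1{2\pi i}\int_{(2/3)}\gamma(-u)\zeta(1-2u)\Big(\frac{Q^2}\ell\Big)^{-u}\frac{du}u\\
&=-\frac1{2\pi i}\int_{(-2/3)}\gamma(u)\zeta(1+2u)\Big(\frac{Q^2}\ell\Big)^u\frac{du}u .
\end{align*}
(Non-diagonal main terms of this kind also arise in \cite{CL}.) Together with \eqref{eq:diag}, the main terms add up to
\[
\frac2{\sqrt\ell}\operatorname*{Res}_{u=0}\frac{\gamma(u)\zeta(1+2u)}u\Big(\frac{Q^2}\ell\Big)^u=\frac1{\sqrt\ell}\Big(\log\frac q\ell+c_k\Big).
\]
This proves \eqref{eq:goal}. \qed

\section{The One-Level Density}\label{sec:old}

We prove that
\begin{equation}\label{eq:wold}
\E[wD(f,\phi)]=\widehat\phi(0)+O(1/\log q),
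\end{equation}
both for $w=1$, which is Theorem \ref{thm:old}, and for $w$ as in \eqref{eq:w}. We may assume that $\phi$ is real and that $\widehat\phi$ is supported in $[-3+3\eta,3-3\eta]$, where $0<\eta<\frac12$.

\subsection{The Explicit Formula}
The coefficient of $p^{-js}$ in $-L'(s,f)/L(s,f)$ is $(\lambda(p^j)-\chi(p)\lambda(p^{j-2}))\log p$, with $\lambda(p^{-1})=0$. The explicit formula \cite[Theorem 5.12]{IK} and Deligne's bound give
\[
D(f,\phi)=\widehat\phi(0)-\frac2{\log q}\Re(S_1-S_2)+O\Big(\frac1{\log q}\Big),
\]
where
\[
S_1=\sum_n\frac{\Lambda(n)\lambda(n)}{\sqrt n}\widehat\phi\Big(\frac{\log n}{\log q}\Big),\qquad S_2=\sum_p\frac{\chi(p)\log p}p\widehat\phi\Big(\frac{2\log p}{\log q}\Big).
\]
It suffices to show that $\E[\ov\chi(r)\lambda(r^2)S_i]\ll1$ for each fixed $r$. For $S_2$ this follows at once from \eqref{eq:point} and \eqref{eq:kappa}.

In $S_1$, the powers of primes dividing $r$ contribute $O(1)$, so we may replace $\lambda(r^2)\lambda(n)$ by $\lambda(r^2n)$. The terms with $n\ll q^{1/2}$ are negligible by \eqref{eq:point}. After a smooth dyadic partition, it remains to prove
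\begin{equation}\label{eq:primes}
\sum_n\frac{\Lambda(n)}{\sqrt n}W\Big(\frac nY\Big)\E[\ov\chi(r)\lambda(r^2n)]\ll q^{-\eta/2+\eps}\qquad(q^{1/2}\le Y\ll q^{3-3\eta}),
\end{equation}
where $W$ is supported in $[\frac12,2]$ and has bounded derivatives.

\subsection{The Sum over Primes}
As in \cite{DPR}, a combinatorial decomposition takes the place of GRH. Vaughan's identity \cite[Chapter 13]{IK}, with both parameters equal to $Y^{1/3}$, writes $\Lambda$ on $[Y/2,2Y]$ as a sum of three convolutions of sequences $a_m,b_n\ll q^\eps$. In all three, $m\ll Y^{2/3}\ll q^{2-2\eta}$. In two of them $b_n$ is $1$ or $\log n$, and in the third $n\ll Y^{2/3}$.

Localize $n$ smoothly to $n\asymp N$, and restrict $m$ to the resulting range $m\asymp Y/N$. By \eqref{eq:hecke},
\[
\lambda(r^2mn)=\sum_{d\mid(r^2m,n)}\mu(d)\chi(d)\lambda(r^2m/d)\lambda(n/d).
\]

Suppose that $N>q^{2-\eta}$. Then $b_n$ is $1$ or $\log n$, and $d\ll Y/N\ll q^{1-2\eta}$. For fixed $m$ and $d$, the sum over $n/d$ is smooth and has length $N/d\gg q^{1+\eta}$. By \eqref{eq:dual} it is negligible for every $f$.

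Suppose that $N\le q^{2-\eta}$. Separate the variables in $W(mn/Y)$ by Mellin inversion, and apply Lemma \ref{lem:bi} for each $d$, which carries a weight $O(1/d)$. The error terms total $O(q^{-\eta/2+\eps})$. In the main terms $n=r^2m$, so $n\asymp Y^{1/2}$, and they contribute
\[
\ll q^\eps\sum_{n\asymp Y^{1/2}}\frac{|\kappa(n/r)|}n\ll q^\eps(Y^{-1/2}+q^{-1})\ll q^{-1/4+\eps}.
\]
This proves \eqref{eq:primes}, and hence \eqref{eq:wold}. \qed

\section{Proof of Corollaries \ref{cor:jac} and \ref{cor:grh} (Applications)}\label{sec:cor}

The Jacobian $J_1(q)$ has dimension $(q-5)(q-7)/24$. It is isogenous over $\mathbb Q$ to a product of abelian varieties $A_f$, one for each Galois orbit of weight two newforms on $\Gamma_1(q)$, and $\dim A_f$ is the size of the orbit. By a theorem of Shimura \cite{Sh}, the condition $L(\frac12,f)\ne0$ is constant on each orbit. By Kato \cite[Corollary 14.3]{Ka}, it implies that $A_f(\mathbb Q)$ is finite. Let $A$ be the product of the $A_f$ over the orbits where the condition holds. Theorem \ref{thm:nv} with $k=2$ then gives Corollary \ref{cor:jac}.

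For Corollary \ref{cor:grh}, choose an even Schwartz function $\phi\ge0$ with $\phi(0)=1$, $\operatorname{supp}\widehat\phi\subset(-3,3)$ and $\widehat\phi(0)\le\frac13+\eps$. One may take $\widehat\phi=\psi*\psi$, where $\psi\in C_c^\infty(-\frac32,\frac32)$ is real and even, has integral $1$, and is close to $\frac13\one_{[-3/2,3/2]}$ in $L^2$. Under the Riemann Hypothesis, $\one_{L=0}\le D(f,\phi)$. By \eqref{eq:wold} and Lemma \ref{lem:weight}, the proportion of $f$ with $L=0$ has upper limit at most $\frac13+\eps+P^{-1/2}$. Let $\eps\to0$ and $P\to\infty$. \qed

\section{Proof of Lemmas \ref{lem:bi} and \ref{lem:tri} (The Bilinear and Trilinear Bounds)}\label{sec:bounds}

\subsection{The Bilinear Bound}
If $m=qm'$, then $\lambda(m)=\lambda(q)\lambda(m')$ and $m'\le q$. By Cauchy--Schwarz and \eqref{eq:ls}, these terms contribute $O(q^{-1/2+\eps}(1+N/q)^{1/2})$, which is acceptable.

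For $q\nmid m$, write $\lambda(m)=\chi(m)\ov\lambda(m)$ and apply \eqref{eq:pet}. The diagonal gives the stated main term. The remaining terms carry the factor $\kappa(gmd)$, so by \eqref{eq:kappa} we may fix the unit $y\equiv md\pmod q$. We may also restrict to dyadic ranges $m\asymp M$ and $n\asymp N$. Absorb $m^{-1/2}$ and $n^{-1/2}$ into $a_m$ and $b_n$, which then have $\ell^2$ norms $O(1)$. We must bound
\[
\sum_{q\mid r}\frac1r\sum_{m,n}a_mb_nJ_{k-1}\Big(\frac{4\pi\sqrt{mn}}r\Big)\sumstar_{\substack{d\bmod r\\md\equiv y\,(q)}}e\Big(\frac{md+n\ov d}r\Big).
\]
On a dyadic range of $r$, \eqref{eq:bessel} removes the Bessel function. This twists $a_m$ and $b_n$ by unimodular factors that do not depend on $r$, and gains a factor $\min(1,\sqrt{MN}/r)$.

Suppose first that $q^2\mid r$, so that $M,N\le r$. By orthogonality,
\[
\sum_{u\bmod q}\ \sum_{d\bmod r}\Big|\sum_{m\equiv u\,(q)}a_me\Big(\frac{md}r\Big)\Big|^2\ll r,\qquad\sum_{d\bmod r}\Big|\sum_nb_ne\Big(\frac{nd}r\Big)\Big|^2\ll r .
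\]
So the sum over $m,n,d$ is $O(r)$. These moduli contribute $\ll\sum_{q^2\mid r,\ r\le q^{200}}\sqrt{MN}/r\ll\sqrt{MN}q^{-2+\eps}$.

Now let $r=cq$ with $q\nmid c$ and $c\asymp C$. By the Chinese remainder theorem, the sum over $d$ equals
\[
e\Big(\frac{\ov c(y+mn\ov y)}q\Big)\sumstar_{x\bmod c}e\Big(\frac{\ov q(mx+n\ov x)}c\Big).
\]
For $0\le u<q$, put $A_u(\xi)=\sum_va_{u+qv}e(v\xi)$, and define $B_u(\xi)$ from $b_n$ in the same way. The matrix $\big(e(uu'\ov{cy}/q)\big)_{u,u'}$ has norm $\sqrt q$. Hence the sum over $m,n,d$ has absolute value at most
\[
\sqrt q\sumstar_{x\bmod c}\Big(\sum_u\Big|A_u\Big(\frac xc\Big)\Big|^2\Big)^{1/2}\Big(\sum_{u'}\Big|B_{u'}\Big(\frac{\ov x}c\Big)\Big|^2\Big)^{1/2}.
\]
Sum over $c$, use Cauchy--Schwarz, and apply \eqref{eq:als} to each residue class separately. The range $c\asymp C$ contributes
\[
\ll\min\Big(1,\frac{\sqrt{MN}}{Cq}\Big)\frac1{C\sqrt q}\Big(C^2+\frac Mq\Big)^{1/2}\Big(C^2+\frac Nq\Big)^{1/2}\ll\frac{\sqrt{M+N}}q+\frac{\sqrt{MN}}{q^{3/2}} .
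\]
There are $O(\log q)$ such ranges, and Lemma \ref{lem:bi} follows. \qed

\subsection{The Trilinear Bound}
We begin with a Petersson formula that includes the root number. For $q\nmid m$,
\begin{equation}\label{eq:rootpet}
\E[\epsilon_f\chi(g)\lambda(m)\ov\lambda(n)]=\frac{2\pi}{\sqrt q}\sum_{q\nmid h}\frac{\kappa(gm\ov h)}hS(m\ov q,n;h)J_{k-1}\Big(\frac{4\pi}h\sqrt{\frac{mn}q}\Big).
\end{equation}
To prove this, insert \eqref{eq:root} and apply \eqref{eq:pet} to $\ov\lambda(nq)\lambda(m)$, with $r=hq$. There is no diagonal term, and the exponential sum is
\[
\sumstar_{d\bmod hq}\chi(d)e\Big(\frac{nd}h+\frac{m\ov d}{hq}\Big).
\]
If $q\mid h$, the shift $\ov d\mapsto\ov d+h$ multiplies this sum by $e(m/q)$, so it vanishes. If $q\nmid h$, it equals $\chi(m\ov h)\tau(\ov\chi)S(m\ov q,n;h)$. Since $\tau(\chi)\tau(\ov\chi)=(-1)^kq$, we obtain \eqref{eq:rootpet}.

\subsubsection*{Reduction to a counting problem}
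Apply \eqref{eq:rootpet} with $g\ell$ and $\ell j$ in place of $g$ and $n$. By \eqref{eq:kappa}, after changing $g$, we may replace the factor $\kappa$ by the condition $h\equiv g\ell m\pmod q$. The claimed bound increases with $M$, $B$ and $K$, so we may restrict to
\[
m\in[M,2M),\qquad\ell\in[B,2B)\cap[1,q),\qquad j\in\mathcal I,\qquad h\in[H,2H),
\]
where $\mathcal I\subset[K,2K)$ is an interval and $H\le q^{200}$. Put $z=4\pi H^{-1}\sqrt{MBK/q}$. Separating the variables as in \eqref{eq:bessel}, we bound this part of the sum by
\begin{equation}\label{eq:sep}
\frac1{H\sqrt{qMBK}}\int_{\mathbb R}|\Phi(it')|\,|\Sigma(t')|\,dt'.
\end{equation}
Here, with new coefficients $a_m,b_{\ell,h}\ll1$,
\[
\Sigma(t')=\sum_ma_m\sum_{\substack{\ell,h\\h\equiv g\ell m\,(q)}}b_{\ell,h}\sumstar_{x\bmod h}e\Big(\frac{m\ov qx}h\Big)Y\Big(\frac{\ell\ov x}h\Big),\qquad
Y(\xi)=\sum_{j\in\mathcal I}\Big(\frac Kj\Big)^{1/2}j^{i(t-t'/2)}e(j\xi).
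\]
With $T=1+|t|+|t'|$, partial summation gives
\begin{equation}\label{eq:Y}
Y(\xi)\ll\min(K,T/\|\xi\|).
\end{equation}

Write $m=u+qv$ with $0<u<q$ and $0\le v\le U$, where $U=1+2M/q$. Apply Cauchy--Schwarz in $m$, and then \eqref{eq:spacing} for each $u$. Since $(\ell,h)$ determines $u$, we obtain $|\Sigma(t')|^2\ll MU\mathcal N$, where
\[
\mathcal N=\sum_{\substack{\ell,h,\ell',h'\\\ell h'\equiv\ell'h\,(q)}}\ \sum_{\substack{x,x'\\\|x/h-x'/h'\|\le1/U}}\Big|Y\Big(\frac{\ell\ov x}h\Big)\Big|^2 .
\]
Here $\ell,\ell',h,h'$ are prime to $q$, and $x,x'$ are reduced residues modulo $h,h'$. Let $n/(hh')$ be a representative of $x/h-x'/h'$ modulo $1$ of least absolute value, and let $c\in(-h/2,h/2]$ be the residue of $\ell\ov x$. Then $|n|\le4H^2/U$, the pair $(x,n)$ determines $x'$, and
\begin{equation}\label{eq:cong}
h'x\equiv n,\qquad cx\equiv\ell,\qquad cn\equiv\ell h'\pmod h .
\end{equation}
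We split $\mathcal N$ into three parts.

\subsubsection*{The terms with $n=0$}
Here $h=h'$ and $x=x'$. Also $\ell=\ell'$, because both are less than $q$. By orthogonality,
\[
\sum_{x\bmod h}|Y(\ell x/h)|^2\le h\,\#\{j,j'\in\mathcal I:\ell j\equiv\ell j'\ (\mathrm{mod}\ h)\}\ll HK+K^2(\ell,h).
\]
These terms contribute $O(q^\eps BH(HK+K^2))$.

\subsubsection*{The terms with $n\ne0$ and $c=0$}
Here $h\mid\ell$, so $H\le2B$. Since $\ell,h,h'$ determine $\ell'$, there are $O(q^\eps BH)$ quadruples. By \eqref{eq:cong}, $n$ is a multiple of $(h,h')$, and each $n$ allows at most $(h,h')$ values of $x$. So each quadruple has $O(H^2/U)$ pairs $(x,x')$. These terms contribute $O(q^\eps B^2H^2K^2/U)$.

\subsubsection*{The terms with $cn\ne0$}
Fix the quadruple $(\ell,h,\ell',h')$. By \eqref{eq:cong}, a pair $(c,n)$ allows at most $(c,h,h')=(\ell,h,h')$ values of $x$. If $|c|\asymp C$, then $cn$ is a nonzero integer of size $O(CH^2/U)$ in a fixed class modulo $h$. So there are $O(q^\eps(1+CH/U))$ such pairs. By \eqref{eq:Y}, the quadruple contributes
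\[
\ll q^\eps(\ell,h,h')\max_{C\ge1}\ \min\Big(K,\frac{TH}C\Big)^2\Big(1+\frac{CH}U\Big)\ll q^\eps(\ell,h,h')\Big(K^2+\frac{KTH^2}U\Big).
\]
Now count the quadruples with $(\ell,h,h')=d$. There are $O(BH/d^2)$ choices of $\ell$ and $h'$. The product $\ell'h\le4BH$ is then fixed modulo $q$, which leaves $O(q^\eps(1+BH/q))$ choices of $\ell'$ and $h$. Summing over $d$, these terms contribute
\[
\ll q^\eps BH\Big(1+\frac{BH}q\Big)\Big(K^2+\frac{KTH^2}U\Big).
\]

\subsubsection*{Conclusion}
Adding the three parts and using $B<q$, we find
\[
\frac{|\Sigma(t')|^2}{qMBKH^2}\ll\frac{U\mathcal N}{qBKH^2}\ll q^\eps\bigg(\frac{UK}q+\frac{BK}q+T\Big(\frac Hq+\frac{BH^2}{q^2}\Big)\bigg).
\]
We have $T\le(1+|t|)(1+z)(1+\frac{|t'|}{1+z})$ and $\min(1,z)^2(1+z)\ll\min(z,z^2)$. By \eqref{eq:bessel}, the square of \eqref{eq:sep} is therefore
\[
\ll q^\eps(1+|t|)\bigg(\frac{UK}q+\frac{BK}q+\frac{zH}q+\frac{B(zH)^2}{q^2}\bigg).
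\]
Finally, $U=1+2M/q$ and $zH\ll\sqrt{MBK/q}$. Summing over the dyadic ranges proves Lemma \ref{lem:tri}. \qed

\end{document}
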